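# The classification of arclength null quadrature domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all smoothly bounded arclength null quadrature domains in the plane, with no assumption on their topology or their behaviour at infinity. Apart from the half-plane and the exterior of a disc, each is the complement of a row of convex sets with a common axis of symmetry. The widths of these sets and one distance between neighbours determine the domain. They can be prescribed freely, provided the widths have infinite sum in each direction. This solves a problem of Khavinson, Lundberg and Teodorescu, proves a conjecture of Eremenko and Lundberg, and shows that roof functions need not exist. We also deduce the complete list of planar exceptional domains.

## 1. Introduction

Throughout, $\Omega\subsetneq\mathbb C$ is a connected open set which, near each boundary point, is the region on one side of a $C^\infty$ arc. Some regularity is needed to exclude the non-Smirnov examples of [KLT]. The components of $K=\mathbb C\setminus\Omega$, bounded or not, are called *holes*. The unit normal pointing into $\Omega$ is $\nu$, regarded as a complex number.

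A holomorphic function $g$ is in the Smirnov class $E^1(\Omega)$ if $\int_{\gamma_j}|g|\,ds$ is bounded, where the $\gamma_j$ are the rectifiable boundaries of some exhaustion of $\Omega$. The domain is an *arclength null quadrature domain* (NQD) if
$$\int_{\partial\Omega}g\,ds=0\qquad\text{for all }g\in E^1(\Omega).$$
A *roof function* is a positive harmonic function $u$ on $\Omega$ with $\nabla u=\nu$ on $\partial\Omega$. A domain with a roof function is *quasi-exceptional*. It is *exceptional* if moreover $u=0$ on $\partial\Omega$.

### Previous results

Sakai [S] classified the null quadrature domains for area. The classification problem for arclength was posed in [KLT] and again in [EL, KL].

- Khavinson and Lundberg [KL] proved that an NQD with finitely many boundary components has a roof function. Whether every NQD has one is their Question 1.
- Eremenko and Lundberg [EL] described finitely connected and periodic quasi-exceptional domains by Abelian differentials, subject to unsolved period and univalence conditions. They constructed examples whose double has genus one, and conjectured that both types exist in every genus. Traizet [T2] constructed periodic examples with small holes by perturbation.
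- Traizet [T1] classified the exceptional domains that are finitely connected, or periodic with finitely connected quotient. They are the half-plane, the exterior of a disc, the double hairpin of [HHP], and the hollow vortex rows of [BSS]. Whether this list is complete in general is stated as open in [BK].
- Bi [Bi] recently proved that a connected properly embedded minimal surface in $\mathbb R^3$ with density two at infinity is a catenoid or a Scherk surface. This bears on exceptional domains through Traizet's correspondence. General NQDs do not correspond to complete embedded minimal surfaces.

### New results

Let $\mathcal I$ be a finite or infinite set of consecutive integers containing $0$ and $1$. A sequence $(\ell_k)_{k\in\mathcal I}$ in $(0,\infty]$ is *admissible* if $\ell_k=\infty$ exactly when $k$ is the least or the greatest element of $\mathcal I$, and
$$\sum_{k\le0}\ell_k=\sum_{k\ge1}\ell_k=\infty .$$

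**Theorem 1.**

(a) *Let $\Omega$ be an NQD other than a half-plane or the exterior of a disc. After a rigid motion, every hole is strictly convex and symmetric about the real axis. The holes $K_k$ can be numbered from left to right, and their widths $\ell_k=|K_k\cap\mathbb R|$ form an admissible sequence.*

(b) *For every admissible sequence and every $\delta>0$ there is exactly one such NQD, up to horizontal translation, with these widths and with $\operatorname{dist}(K_0,K_1)=\delta$.*

Section 5 gives a conformal parametrization of each of these domains.

**Theorem 2.**

(a) *For each $n\ge0$, the NQDs with two unbounded and $n$ bounded holes are parametrized by $(\ell_1,\dots,\ell_n,\delta)\in(0,\infty)^{n+1}$. All are quasi-exceptional.*

(b) *A periodic sequence of widths, of any period, gives a periodic domain with a periodic roof function.*

(c) *The NQDs with widths $\ell_k=\log(3+|k-\frac12|)$, $k\in\mathbb Z$, have no roof function.*

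Parts (a) and (b) prove the Eremenko–Lundberg conjecture. Part (c) answers Question 1 of [KL] in the negative.

**Theorem 3.** *Every exceptional domain in the plane is a half-plane, the exterior of a disc, a double hairpin, or a periodic row with one hole per period, that is, a domain of [BSS].*

Theorems 1 and 2 are the main new results. Theorem 3 should also be obtainable from [Bi] by extending Traizet's correspondence to infinite connectivity. The proof given here is independent of [Bi] and uses no minimal surface theory.

### Method

The main step is symmetry. We map $\Omega$ onto a horizontal slit domain. There the quadrature identity produces two Cauchy transforms of positive measures whose product is constant. Melnikov's curvature identity [M], in the one-coordinate form of [CMPT], then forces the slits onto one line.

Curvature was used to study vanishing Cauchy transforms in [TV]. The function $G$ of Section 4 comes from Traizet's correspondence [T1, T2]. The formulas of Section 5 are a form of the Weierstrass representation, which also appears in [Bi].

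We write $D_R$ for the disc of radius $R$ about $0$, and $\mathbb H$ for the upper half-plane.

## 2. Extending the normal

Since $K$ has interior points, $\infty$ has harmonic measure zero in $\Omega$. Hence $\bar\nu$ has a unique bounded harmonic extension $h$ to $\Omega$. It is smooth on $\overline\Omega$, and $|h|\le1$.

**Lemma 2.1.** *If $\Omega$ is an NQD, then $h$ is holomorphic. If $\Omega$ has a roof function $u$, then $h=2\partial u$, so again $h$ is holomorphic.*

*Proof.* Let $\mathcal G(z,a)$ be Green's function. On the boundary $2\partial_z\mathcal G=\bar\nu\,\partial_\nu\mathcal G$, so
$$h(a)=\frac1\pi\int_{\partial\Omega}\partial_z\mathcal G(z,a)\,ds,\qquad \bar\partial h(a)=\frac1\pi\int_{\partial\Omega}g\,ds,\quad g=\partial_z\partial_{\bar a}\mathcal G .$$
Harnack's inequality in $a$ justifies the differentiation and shows that $g\in L^1(\partial\Omega)$.

The function $g$ is a multiple of the Bergman kernel. It is holomorphic, smooth up to the boundary, and in $L^2(\Omega)$. By Cauchy–Schwarz and Sard's theorem there are circles $|z|=R_j\to\infty$, transversal to $\partial\Omega$, on which the integrals of $|g|\mathbf 1_\Omega$ are bounded. Pushing $\partial(\Omega\cap D_{R_j})$ slightly inwards shows that $g\in E^1(\Omega)$. Thus $\bar\partial h=0$ if $\Omega$ is an NQD.

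For the second assertion we follow [EL, Lemma 2]. The metric $|\nabla u|\,|dz|/(u+R)$ has curvature $-1$ away from its zeros, and has density at most $1/R$ on $\partial\Omega$. Ahlfors' comparison with the hyperbolic metric of $\{|z-a|<R\}$ gives $|\nabla u(a)|\le2(u(a)+R)/R$. Letting $R\to\infty$ shows that $2\partial u$ is bounded. Its boundary values are $\bar\nu$, so it equals $h$. ∎

If $h$ is constant, $\Omega$ is a half-plane. If $h$ is holomorphic and nonconstant, Hopf's lemma gives $\partial_\nu\log|h|<0$. By the Cauchy–Riemann equations, the boundary of each hole then has positive curvature. So each hole is strictly convex, and in particular contains no line.

## 3. A curvature identity

Put $\tau(z)=\operatorname{Im}(1/z)$. For distinct nonzero $a,b$, expansion gives
$$\tau(a)\tau(b)+\big(\tau(a)-\tau(b)\big)\tau(a-b)=\mathcal M(a,b):=\frac{(\operatorname{Im}a\bar b)^2}{|a|^2|b|^2|a-b|^2}.\tag{3.1}$$
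The kernel $\mathcal M$ is one quarter of the squared Menger curvature of $0,a,b$. It is homogeneous of degree $-2$ and vanishes exactly when these points are collinear.

Fix radial cutoffs with values in $[0,1]$: let $\eta\in C_c^\infty(D_1)$ equal $1$ near $0$, and let $\chi\in C_c^\infty(D_3)$ equal $1$ on $D_2$. Define the real-weighted average
$$A(f)=-\frac1{2\pi}\int f(z)\,\frac{\chi'(|z|)}{|z|}\,dx\,dy .$$

**Lemma 3.1.** *Let $f_1,f_2\in L^2(D_4)$ satisfy $\bar\partial f_i=\pi\mu_i$, where the $\mu_i$ are positive measures vanishing near $0$. Put $\hat\mu_i=\chi\mu_i$ and $\mathcal T=\frac1\pi\operatorname{Im}\langle\bar\partial(f_1f_2),\eta\tau\rangle$. Then*
$$\iint\mathcal M\,d\hat\mu_1d\hat\mu_2+A(\operatorname{Im}f_1)A(\operatorname{Im}f_2)=\operatorname{Im}f_1(0)\operatorname{Im}f_2(0)+\mathcal T+\mathrm{Err},$$
*where $|\mathrm{Err}|\le C\|f_1\|_2\|f_2\|_2$. Moreover, $\mathrm{Err}\to0$ along any $L^2$-bounded sequence of such pairs for which all weak limits of the $\hat\mu_i$ are carried by $\mathbb R$.*

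*Proof.* In $D_2$ we have
$$f_i(z)=\int\frac{d\hat\mu_i(a)}{z-a}+e_i(z),$$
where $e_i$ is the Cauchy transform of $\pi^{-1}f_i\bar\partial\chi$. Thus $e_i$ is holomorphic in $D_2$ and $e_i(0)=A(f_i)$. Also
$$\|\hat\mu_i\|+\|e_i\|_{C^1(D_1)}\le C\|f_i\|_2.$$
A measure of the form $\bar\partial f$ with $f\in L^2$ has no atoms, as one sees by testing with shrinking cutoffs.

Let $\varphi=\eta\tau$. Then
$$\frac1\pi\langle\bar\partial(f_1f_2),\varphi\rangle=\iint\frac{\varphi(a)-\varphi(b)}{a-b}\,d\hat\mu_1(a)d\hat\mu_2(b)+\int\varphi e_2\,d\hat\mu_1+\int\varphi e_1\,d\hat\mu_2 .$$
For smooth measures this is the product rule. The general case follows by mollification. Indeed, the functions converge in $L^2_{\rm loc}$, and the kernel is bounded near the supports and continuous off the diagonal, which is a null set.

Take imaginary parts and add the product of the two identities
$$\operatorname{Im}f_i(0)=\operatorname{Im}e_i(0)-\int\tau\,d\hat\mu_i.$$
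With $\psi=(1-\eta)\tau$, identity (3.1) gives the stated formula, where
$$\mathrm{Err}=\iint(\psi(a)-\psi(b))\tau(a-b)\,d\hat\mu_1d\hat\mu_2-\sum_i\int\tau\,\big(\eta\operatorname{Im}e_{3-i}-\operatorname{Im}e_{3-i}(0)\big)\,d\hat\mu_i .$$
Since $\psi$ is Lipschitz,
$$|\mathrm{Err}|\le C\iint\frac{|\operatorname{Im}(a-b)|}{|a-b|}\,d\hat\mu_1d\hat\mu_2+C\sum_i\|f_{3-i}\|_2\int\frac{|\operatorname{Im}a|}{|a|}\,d\hat\mu_i .$$
This proves the bound. Along an $L^2$-bounded sequence the limit measures again have no atoms, so we may pass to the limit in these integrals. They vanish for measures carried by $\mathbb R$. ∎

## 4. Symmetry

**Proposition 4.1.** *Suppose $h$ is holomorphic and nonconstant. After a rigid motion of $\Omega$, there are a locally finite union $E\subsetneq\mathbb R$ of disjoint nondegenerate closed intervals and a conformal map $Z:\mathbb C\setminus E\to\Omega$ such that*
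$$Z(\bar w)=\overline{Z(w)},\qquad Z'=1+\tfrac12(q+q^{-1}).$$
*Here $\operatorname{Re}q>0$, $q>0$ on $\mathbb R\setminus E$, and $\arg q=\pi/2$ on the upper side of $E$.*

*Proof.* Assume $0\in\Omega$. Put $f=h\mathbf 1_\Omega$, and let $\mu$ be arclength on $\partial\Omega$ divided by $2\pi$. Since $\bar\partial\mathbf 1_\Omega=\frac12\nu\,ds$,
$$\bar\partial f=\pi\mu,\qquad\bar\partial(f^2)=-\partial\mathbf 1_K .$$
The first equation gives $\mu(D_R)\le CR$. The second gives a function $G$ on $\mathbb C$ with
$$\partial G=f^2,\qquad\bar\partial G=-\mathbf 1_K,\qquad G(0)=0 .$$
It is $1$-Lipschitz. Write $f_R(z)=f(Rz)$, $G_R(z)=G(Rz)/R$ and $\mu_R=\bar\partial f_R/\pi$.

**Step 1: the boundary is flat at infinity.** Apply Lemma 3.1 with $f_1=f_2=f_R$. Here
$$\pi\mathcal T=\operatorname{Im}\int_{K/R}\big(\tau\,\partial\eta+\tfrac i2\eta z^{-2}\big).$$
Stokes' theorem gives
$$\int_{K/R}\eta z^{-2}=\pi h(0)^2+\int G_R\,z^{-2}\,\bar\partial\eta .$$
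So $\mathcal T$ is bounded independently of $R$. By scale invariance, $\iint\mathcal M\,d\mu\,d\mu<\infty$. The tails of this integral tend to zero. Hence every weak limit of $\mu_R$ as $R\to\infty$ is carried by a line through $0$.

**Step 2: $K$ has density zero at infinity.** Let $S_j$ be any unions of holes, and let $R_j\to\infty$. We have $|\nabla\mathbf 1_{S_j/R_j}|\le2\pi\mu_{R_j}$. By BV compactness and Step 1, the densities $|S_j\cap D_{R_j}|/|D_{R_j}|$ can accumulate only at $0,\frac12,1$. So there is $R_0$ such that no union of holes has density in $[\frac1{10},\frac25]$ in any $D_R$ with $R\ge R_0$.

A convex set containing no line has limiting density less than $\frac12$. Each hole therefore has limiting density $0$. By continuity in $R$, each hole has density less than $\frac1{10}$ for all $R\ge R_0$. Adding one at a time the finitely many holes that meet $D_R$, we see that the same is true of $K$. Hence the density of $K$ tends to $0$.

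**Step 3: choice of coordinates.** The $f_R$ are bounded and the $\mu_R$ have locally bounded mass, so the $f_R$ are precompact in $L^1_{\rm loc}$. Fix $R_j\to\infty$ along which $f_{R_j}\to f_\infty$ almost everywhere, $\mu_{R_j}\to\mu_\infty$, and $G_{R_j}$ converges locally uniformly.

By Step 2 the limit of $G_{R_j}$ is entire. Being Lipschitz, it equals $cz$ for some constant $c$, and $f_\infty^2=c$. Rotate $\Omega$ so that $c=-\alpha^2\le0$.

Then $f_\infty=-iv$ with $v$ real and $v^2=\alpha^2$, and $2\pi\mu_\infty=v_y-iv_x$. Thus $v_x=0$, and $\mu_\infty$ is invariant under horizontal translations. By Step 1 it is carried by $\mathbb R$.

The function $\operatorname{Im}h$ takes both signs. This is clear if some hole is bounded. If some hole is unbounded, its boundary contributes to $\mu_\infty$, so $v$ is nonconstant and takes both signs. Move the origin to a point of $\Omega$ where $h$ is real, and renormalize $G(0)=0$. The limits above do not change.

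**Step 4: the slit map.** Let $W=\frac12(z-G)$. In $\Omega$ it is holomorphic, with $W'=\frac12(1-h^2)$. On each hole it equals $\operatorname{Re}z$ plus a complex constant.

If $W(z_1)=W(z_2)$ with $z_1\ne z_2$, then $|G(z_1)-G(z_2)|=|z_1-z_2|$. Since $|G'|<1$ in $\Omega$, the segment $[z_1,z_2]$ lies in one hole.

Next, $W(R_jz)/R_j\to\frac12(1+\alpha^2)z$ locally uniformly. Also, $s\mapsto\operatorname{Re}(\bar\zeta\,W(s\zeta))$ is nondecreasing when $|\zeta|=1$. Hence
$$W^{-1}(D_{4R_j})\subset D_{12R_j}\quad\text{for large }j.\tag{4.1}$$
So $W$ is proper and has degree one. It therefore maps $\Omega$ conformally onto $\mathbb C\setminus E$, where $E=W(K)$ is a locally finite union of disjoint closed horizontal intervals. Let $Z$ be the inverse map.

**Step 5: the slits are collinear.** Set $q=\frac{1-h}{1+h}\circ Z$. Then $\operatorname{Re}q>0$, the value $q(0)$ is real, and $Z'=1+\frac12(q+q^{-1})$. With $w=W(z)$,
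$$q\,dw=\tfrac12(1-h)^2dz,\qquad q^{-1}dw=\tfrac12(1+h)^2dz .\tag{4.2}$$
On $\partial\Omega$ we have $dz=-i\nu\,ds$ and $h=\bar\nu$. Applying Stokes' theorem in $\Omega$ to (4.2), multiplied by a test function of $w$, gives
$$\bar\partial(-q)=\pi\mu_1,\qquad\bar\partial(q^{-1})=\pi\mu_2,$$
where
$$\mu_1=W_*\big((1-\operatorname{Re}\nu)\mu\big),\qquad\mu_2=W_*\big((1+\operatorname{Re}\nu)\mu\big).$$
Both measures are positive. By strict convexity, both have support $E$.

Apply Lemma 3.1 to $f_1=-q(R_j\,\cdot)$ and $f_2=q^{-1}(R_j\,\cdot)$.

- By (4.1) and (4.2), these functions are bounded in $L^2(D_4)$.
- By Steps 3 and 4, the limit measures are carried by $\mathbb R$. So $\mathrm{Err}\to0$.
- We have $\operatorname{Im}f_i(0)=0$. Also $\mathcal T=0$, because $f_1f_2=-1$.
- Since $\operatorname{Im}(q+q^{-1})\,|W'|^2=\operatorname{Im}h^2$,
$$\int_{D_4}|\operatorname{Im}f_1-\operatorname{Im}f_2|\le\int_{D_{12}}|\operatorname{Im}f_{R_j}^2|\to0 .$$
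So $\liminf A(\operatorname{Im}f_1)A(\operatorname{Im}f_2)\ge0$.

It follows that $\iint\mathcal M\,d\mu_1d\mu_2=0$. Thus $E$ lies on a line through $0$. Since $E$ contains a horizontal segment, $E\subset\mathbb R$.

**Step 6: reflection.** On $\partial\Omega$ we have $W'\nu=i\operatorname{Im}\nu$. So the upper and lower boundary arcs of a hole correspond to the upper and lower sides of its slit. There $\arg q$ equals $\pi/2$ and $-\pi/2$ respectively.

The bounded harmonic function $\arg q(w)+\arg q(\bar w)$ thus has boundary values zero outside a countable set, and so vanishes. Hence $q>0$ on $\mathbb R\setminus E$ and $q(\bar w)=\overline{q(w)}$. Since $Z(0)=0$, the map $Z$ has the same symmetry. ∎

## 5. Balanced sets

From now on $w=t+iy$. Let $\emptyset\ne E\subsetneq\mathbb R$ be a locally finite union of disjoint nondegenerate closed intervals, called *bands*. The components of $\mathbb R\setminus E$ are *gaps*. In $\mathbb H$ define
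$$\log q=\rho+i\theta=\rho(i)+\frac12\int_E\Big(\frac1{s-w}-\frac s{1+s^2}\Big)ds,\tag{5.1}$$
where $\rho(i)$ is a free real constant.

Then $0<\theta<\pi/2$, with boundary values $\frac\pi2\mathbf 1_E$. The function $q^2$ is meromorphic in $\mathbb C$, with simple poles at the left ends of bands and simple zeros at their right ends. The function $\rho$ strictly increases on each gap and strictly decreases on each band.

Put $\omega=\theta-i\rho$, so that $q=e^{i\omega}$, and set
$$P=\int\cos\omega\,dw,\qquad Q=\int\sin\omega\,dw,\qquad p=\operatorname{Im}P,\qquad r=\operatorname{Im}Q .$$
These functions are continuous on $\overline{\mathbb H}$, and $p_y,r_y>0$ in $\mathbb H$. On the real axis,
$$(P',Q')=\begin{cases}(\cosh\rho,\,-i\sinh\rho)&\text{on gaps},\\(i\sinh\rho,\,\cosh\rho)&\text{on bands}.\end{cases}$$

Call $E$ *balanced* if the constants can be chosen so that $p=0$ on all gaps and $p\ge0$ on $E$. Equivalently,
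$$\int_I\sinh\rho\,dt=0\quad\text{for every bounded band }I,\tag{5.2}$$
with $\rho\le0$ on a band $(-\infty,b]$ and $\rho\ge0$ on a band $[a,\infty)$. By strict concavity, $p$ is then positive in the interior of each band.

In Proposition 4.1, $q$ has the form (5.1), $Z=w+P$, and $Z(\mathbb H)\subset\mathbb H$. So the set $E$ found there is balanced.

**Proposition 5.1.** *Let $E$ be balanced.*

(a) *Either $E$ is one bounded interval, or all gaps are bounded. In the second case $\omega(iy)\to\phi\in(0,\pi/2]$ as $y\to\infty$, the set $E$ has density $2\phi/\pi$ on each half-axis, and the band lengths are admissible.*

(b) *The map $Z=w+P$, extended by reflection, takes $\mathbb C\setminus E$ conformally onto an NQD $\Omega_E$. Its holes correspond in order to the bands and have the same widths. The two holes adjacent to a bounded gap $J$ are at distance*
$$\delta(J)=\int_J(1+\cosh\rho)\,dt .$$
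*Moreover $h=2\partial u$, where $u$ is the even extension of $r\circ Z^{-1}$.*

*Proof.* (a) Since $p\ge0$ in $\mathbb H$, the Herglotz representation gives
$$P'(w)=\kappa+\frac1\pi\int_E\frac{p(s)\,ds}{(s-w)^2},\qquad\kappa=\lim_{y\to\infty}P'(iy)\ge0 .\tag{5.3}$$
On gaps $P'\ge1$, so an unbounded gap forces $\kappa\ge1$. A bounded gap contains a zero of $\rho$, where $P'=1$, and so forces $\kappa<1$.

If there is an unbounded gap, $E$ is therefore a single interval. A half-line is not balanced, because $\rho$ changes sign on it. For $E=[a,b]$ we obtain $Z=w+\sqrt{(w-a)(w-b)}$, which maps onto the exterior of a disc.

Otherwise $\kappa=\cos\phi$ with $0<\phi\le\pi/2$, and $\omega(iy)\to\phi$. In particular, $E$ determines $\rho(i)$. By normality, $\omega(Rw)\to\phi$ locally uniformly in $\mathbb H$. Hence $\mathbf 1_E(Rt)\to2\phi/\pi$ weakly. This gives the density, and with it admissibility.

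(b) Since $\operatorname{Re}Z'>1$ in $\mathbb H$, we have $|Z(w_1)-Z(w_2)|\ge|w_1-w_2|$ on $\overline{\mathbb H}$. On $\mathbb R$, the function $\operatorname{Re}Z$ increases, with slope $1$ on bands, and $\operatorname{Im}Z=p$. Thus $Z(\mathbb H)$ is the region above the graph of a nonnegative function, and reflection gives a conformal map onto a domain $\Omega_E$.

Near an end $a$ of a band, $Z$ is a holomorphic function of $\sqrt{w-a}$ with nonzero derivative. So $\partial\Omega_E$ is analytic. On the upper side of a band $Z'=1+i\sinh\rho$, whence
$$H:=\frac{1-q}{1+q}=\frac{-\sinh\rho-i}{\cosh\rho}=\bar\nu .$$
Therefore $h\circ Z=H=-i\tan(\omega/2)=Q'/(iZ')$. This proves that $h=2\partial u$. The holes are convex by Section 2, and the formulas for widths and distances follow.

It remains to prove the quadrature identity. Let $g\in E^1(\Omega_E)$. A subsequence of the measures $g\,dz|_{\gamma_j}$ converges against $C_0(\mathbb C)$ to a finite measure on $\partial\Omega_E$. Its Cauchy integral is $g$ in $\Omega_E$ and $0$ inside the holes. By the local F. and M. Riesz theorem and Plemelj's formula, this measure is $g\,dz$. Since $h\,dz=-i\,ds$, Cauchy's theorem gives
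$$\int_{\partial\Omega_E}gF\,ds=0$$
whenever $F$ is holomorphic, continuous up to the boundary, and $hF\to0$ at infinity.

For the exterior of a disc, take $F=1$. Otherwise take, in the variable $w$,
$$F_R=\frac{iR}{H(iR)-H(-iR)}\left[\frac{H(w)-H(iR)}{w-iR}+\frac{H(w)-H(-iR)}{w+iR}\right].$$
We have $H(\pm iR)\to\mp i\tan(\phi/2)\ne0$. By the maximum principle on the discs $|w\mp iR|<R/2$, the $F_R$ are uniformly bounded for large $R$. Each vanishes at infinity, and $F_R\to1$ pointwise. Dominated convergence gives $\int g\,ds=0$. ∎

Lemma 2.1 and Propositions 4.1 and 5.1 prove **Theorem 1(a)**.

The common axis of the holes is unique, because it passes through the closest pair of points of $K_0$ and $K_1$. Reversing its direction replaces $E$ by $-E$. So Theorem 1(b) reduces to a statement about balanced sets with bounded gaps. We write $I_k$ for the bands and $J_k$ for the gap between $I_k$ and $I_{k+1}$.

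## 6. Uniqueness

**Proposition 6.1.** *Let $E,\tilde E$ be balanced, with bounded gaps and with bands $\tilde I_k=I_k+d_k$. Then either $d_k$ is constant or, after possibly exchanging the two sets,*
$$|\tilde J_k|>|J_k|\quad\text{and}\quad\delta(\tilde J_k)>\delta(J_k)\qquad\text{for every }k.$$

*Proof.* Assume that $d_k$ is not constant. Let $\sigma=\frac2\pi\operatorname{Re}\int\omega\,dw$, normalized to vanish on $J_0$. Then $\sigma_t=2\theta/\pi$ and $\sigma_y=2\rho/\pi$. Define $\tilde\sigma$ likewise. For real $c$ put
$$V_c(w)=\tilde\sigma(w+c)-\sigma(w).$$
This harmonic function has the following properties.

- It is nondecreasing in $c$, and nondecreasing in $t$ on each closed gap of $E$.
- In the interior of $I_k$ it has the sign of $c-d_k$. In particular, it does not vanish identically on $\mathbb R$.
- We have $V_c=O(1+|w|)$ and $V_c(iy)=o(y)$, because $0\le\sigma_t\le1$ and $\rho(iy)\to0$.

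We use the following Phragmén–Lindelöf principle.

(PL) *A continuous subharmonic function $v\ge0$ on $\overline{\mathbb H}$ that is zero on $\mathbb R$, is $O(1+|w|)$, and satisfies $v(iy)=o(y)$, vanishes identically.*

Indeed, for $\varepsilon>0$ the function $v-\varepsilon y$ is bounded above on the boundary of each quadrant, hence in each quadrant. It is therefore nonpositive in $\mathbb H$.

**Step 1: each component $U$ of $\{V_c\ne0\}\subset\overline{\mathbb H}$ meets $\mathbb R$ in an unbounded set.** Suppose that $V_c>0$ on $U$; the other case is symmetric. By (PL), $U\cap\mathbb R$ is nonempty. Assume it is bounded.

If $b\le c$ and $V_b(t)>0$ at some $t\in U\cap\mathbb R$, then $U$ contains the interior of a band $I_k$ with $d_k<b$. This is the band whose interior contains $t$ or, if $t$ lies in a closed gap, the next band on the right.

Now let $b=d_k<c$ be the least value among the finitely many bands whose interiors lie in $U$. By the preceding observation, $V_b\le0$ on $U\cap\mathbb R$. On the rest of $\partial U$ we have $V_b\le V_c=0$. Applying (PL) to $\mathbf 1_U\max(V_b,0)$ gives $V_b\le0$ in $U$.

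But $V_b=0$ on the bounded band $I_k$. Hopf's lemma gives $\tilde\rho(t+b)<\rho(t)$ throughout its interior. This contradicts (5.2) for $I_k$ and $\tilde I_k$.

**Step 2: $d_k$ is monotone.** Otherwise some $V_c$ has alternating signs at three points $t_1<t_2<t_3$. By Step 1, there is a crosscut of $\mathbb H$, within the component of $t_2$, from $t_2$ to a real point outside $[t_1,t_3]$. It confines the component of $t_1$ or of $t_3$ to a bounded region. This contradicts Step 1.

Exchanging the sets if necessary, we assume that $d_k$ is nondecreasing.

**Step 3: strict comparison.** We treat $J_0$; the other gaps are handled in the same way. For $c\in[d_0,d_1]$, the function $V_c$ is nonnegative to the left of $J_0$, zero on $J_0$, and nonpositive to its right. Put $\Delta_c(t)=\tilde\rho(t+c)-\rho(t)$. On any open interval containing $J_0$ on which $V_c=0$, formula (5.1) and integration by parts give
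$$\Delta_c'(t)=\frac12\int_{\mathbb R}\frac{V_c'(s)}{(s-t)^2}\,ds=\int_{\mathbb R}\frac{V_c(s)}{(s-t)^3}\,ds<0 .$$

For $c=d_0$ this applies to the interior of $I_0\cup J_0$. If $I_0$ is bounded, $\Delta_{d_0}$ has a zero in $I_0$ by (5.2). If $I_0$ is a half-line, then $p$ is positive and concave on it, and $\int p/(1+t^2)\,dt<\infty$. Hence $\rho\to0$ at $-\infty$, and likewise $\tilde\rho\to0$. In both cases $\Delta_{d_0}<0$ on $J_0$.

Similarly $\Delta_{d_1}>0$ on $J_0$. Thus $d_0<d_1$, which means $|\tilde J_0|>|J_0|$.

Since $\partial_c\Delta_c>0$, the equation $\Delta_c(t)=0$ defines a function $c(t)\in(d_0,d_1)$ on $J_0$, and $c'(t)>0$. The map $t\mapsto t+c(t)$ sends $J_0$ into $\tilde J_0$, matches $\rho$ with $\tilde\rho$, and has derivative greater than $1$. Therefore $\delta(\tilde J_0)>\delta(J_0)$. ∎

## 7. Existence

**Compactness.** Since $|\arg(e^{-i\pi/4}q)|\le\pi/4$, the real part of $(e^{-i\pi/4}q)^{\pm3/2}$ is comparable to its modulus. Hence
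$$\int_{\mathbb R}\frac{e^{\pm3\rho/2}}{1+t^2}\,dt\le Ce^{\pm3\rho(i)/2}.\tag{7.1}$$

Consider sets $E_j$ whose endpoints are locally bounded in number and converge. We allow gaps to close up and endpoints to escape to infinity. If the constants $\rho_j(i)$ converge, then $\rho_j\to\rho$ almost everywhere on $\mathbb R$. By (7.1), $e^{\pm\rho_j}\to e^{\pm\rho}$ in $L^1_{\rm loc}$.

Suppose the $E_j$ are balanced and share a bounded band $I$. Then the constants converge automatically, since they are determined by $\int_Ie^{\rho_j}=\int_Ie^{-\rho_j}$. Also $p_j\to p$ locally uniformly on $\mathbb R$. This gives:

(C) *If the limit set is not $\mathbb R$, it is balanced, and no gap has closed up at a finite point.*

For the last assertion, a gap that closed up would leave a zero of $p$ in the interior of a band.

**Finite sequences.** If $\mathcal I=\{0,1\}$, take the dilates of $E=\mathbb R\setminus(-1,1)$. Then $Z=w+\arcsin w$, which is the double hairpin.

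Let $\mathcal I$ be finite with at least three elements, and fix $\gamma>0$. Consider the simplex of gap lengths $x_k\ge0$ with $\sum x_k=\gamma$. Normalize by $\rho(\infty)=0$. Then $\rho<0$ on the left half-line and $\rho>0$ on the right one.

Let $m_k$ be the mean of $\sinh\rho$ over $I_k$, with $m_k=0$ for the two extreme indices, and put $v_k=m_k-m_{k+1}$. The $v_k$ are continuous on the closed simplex, and $\sum v_k=0$. If $x_k=0$, then $v_k>0$. This follows from the strict decrease of $\rho$ on the merged band or, next to a half-line, from the sign of $\rho$.

By Brouwer's theorem, the map
$$x_k\mapsto\frac{\gamma\,(x_k+v_k^+)}{\gamma+\sum_jv_j^+}$$
has a fixed point. There $x_k\sum_jv_j^+=\gamma v_k^+$. If $\sum_jv_j^+>0$, then every $v_k$ is positive, which is impossible. So $v=0$. Consequently all $x_k>0$ and all $m_k=0$, and the set is balanced.

By Proposition 6.1 this zero of $v$ is unique, so it depends continuously on $\gamma$. Hence $\delta(J_0)$ is continuous in $\gamma$. By (7.1), it tends to $0$ as $\gamma\to0$.

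It tends to $\infty$ as $\gamma\to\infty$. Otherwise $|J_0|$ stays bounded along a sequence. Fix a bounded band adjacent to $J_0$ and pass to a limit. By (C), the limit is balanced and has both a bounded and an unbounded gap, contrary to Proposition 5.1(a).

Thus $\delta(J_0)$ takes every positive value.

**Infinite sequences.** Restrict the sequence to $\mathcal I\cap[-N,N]$ and replace its two extreme terms by $\infty$. Take the corresponding balanced set with $\delta(J_0)=\delta$, keeping a bounded band adjacent to $J_0$ fixed. Pass to a subsequence along which every gap length converges in $[0,\infty]$.

By admissibility, the endpoints are locally bounded in number and the artificial half-lines escape to infinity. We have $|J_0|\le\delta$, and the $L^1_{\rm loc}$ convergence preserves the equation $\delta(J_0)=\delta$. So the limit has a bounded gap $J_0$. By (C) it is balanced and no gap has closed up. By Proposition 5.1(a), no gap has become infinite. The limit therefore has the prescribed band lengths.

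Together with Propositions 5.1 and 6.1, this proves **Theorem 1(b)**. ∎

## 8. Proof of Theorem 2

By Lemma 2.1 and Proposition 5.1(b), $\Omega_E$ has a roof function exactly when $r$ is bounded below. Since $r_y>0$, it suffices to test this on $\mathbb R$.

**(a)** The parametrization is Theorem 1. The function $r$ is continuous on $\mathbb R$ and constant on both half-lines, so it is bounded there.

**(b)** Suppose $\ell_{k+n}=\ell_k$. Apply Proposition 6.1 to $E$ and to the same set renumbered by $n$. The differences $|J_{k+n}|-|J_k|$ are all zero, all positive, or all negative. In the last two cases $E$ would have different densities on the two half-axes. So $E$ has a period $L$.

Then $\omega$ has period $L$. Under translation by $L$, the functions $P$ and $Q$ increase by the real constants $L\cos\phi$ and $L\sin\phi$. Hence $\Omega_E$ and $r$ are periodic.

**(c)** Since $\ell_{1-k}=\ell_k$, uniqueness lets us assume $E=-E$. Then $\rho=0$ on the imaginary axis. Suppose that $r>0$ for some choice of its additive constant. The Herglotz representation gives $p\ge y\cos\phi$ and $r\ge y\sin\phi$. The function
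$$N=(p-y\cos\phi)\cos\phi+(r-y\sin\phi)\sin\phi\ge0$$
satisfies $\frac d{dy}N(iy)=\cos(\theta(iy)-\phi)-1$. Therefore
$$N(iy)\text{ is bounded},\qquad\int_0^\infty(\theta(iy)-\phi)^2\,dy<\infty .\tag{8.1}$$

*Case $\phi<\pi/2$.* By (8.1), the Poisson integral $p(iy)-\kappa y$ is bounded. So the averages of $p$ over $[-R,R]$ are bounded.

Let $[a,b]$ be a band. The even extension of $p$ is harmonic in the plane slit along $\mathbb R\setminus(a,b)$. There the function $p-\kappa\operatorname{Re}\sqrt{(w-a)(b-w)}$ is bounded below and has nonnegative boundary values, so it is nonnegative. Thus the mean of $p$ over $I_k$ is at least $\pi\kappa\ell_k/8$, which tends to infinity. Since $E$ has positive density, the averages of $p$ are unbounded. This is a contradiction.

*Case $\phi=\pi/2$.* By (8.1) and Harnack's inequality, $\pi/2-\theta(iR)\le CR^{-1/2}$. The nonnegative harmonic function $\operatorname{Re}\sin\omega-2\theta/\pi$ has boundary values $(\cosh\rho-1)\mathbf 1_E$, and is at most $CR^{-1/2}$ at $iR$. Hence
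$$\int_{E\cap[-R,R]}(\cosh\rho-1)\,dt\le CR^{1/2}.$$
Since $|\sinh\rho|\le(\cosh\rho-1)+\sqrt{2(\cosh\rho-1)}$, Cauchy–Schwarz gives $\int_{-R}^R|p_t|\,dt\le CR^{3/4}$ for large $R$.

The bands meeting $[-R,R]$ have length $O(\log R)$, and $p$ vanishes at their ends. So
$$\int_{-R}^Rp\,dt\le CR^{3/4}\log R.$$
As $\kappa=0$, the function $p$ is the Poisson integral of its boundary values, and this bound gives $p(iy)\to0$. That contradicts $p\ge0$ and $p_y>0$. ∎

## 9. Proof of Theorem 3

Let $\Omega$ be exceptional, and neither a half-plane nor the exterior of a disc. By Lemma 2.1 and Proposition 4.1, $\Omega=\Omega_E$, where $r>0$ in $\mathbb H$ and $r=0$ on $E$.

The argument following (5.3) now applies to $Q$, with bands and gaps exchanged. An unbounded band forces $\sin\phi=1$, and a bounded band forces $\sin\phi<1$. So either $\Omega$ is a double hairpin, or all bands are bounded and $0<\phi<\pi/2$. Assume the latter. Constants below may depend on $\Omega$.

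The function
$$B=\frac{\sin(\omega-\phi)}{\sin(\omega+\phi)}=e^{-2i\phi}\,\frac{q^2-e^{2i\phi}}{q^2-e^{-2i\phi}}$$
is meromorphic in $\mathbb C$. It satisfies $|B|<1$ in $\mathbb H$ and $|B|=1$ on $\mathbb R$. Hence
$$\beta=\frac{B'}{iB}=\frac{-i\sin2\phi\;\omega'}{\sin^2\omega-\sin^2\phi}$$
is positive on $\mathbb R$. We show that $\beta$ is constant.

**Step 1: a family of positive harmonic functions.** Let $\lambda\ge0$ be such that $F=1-\lambda\beta\ge0$ on $\mathbb R$. Define
$$P_\lambda=P-w\cos\phi-i\lambda\sin2\phi\int_{i\infty}^{\omega}\frac{d\zeta}{\cos\zeta+\cos\phi},$$
$$Q_\lambda=Q-w\sin\phi+i\lambda\sin2\phi\int_{i\infty}^{\omega}\frac{d\zeta}{\sin\zeta+\sin\phi}.$$
The integrals are bounded and continuous on the strip $0\le\operatorname{Re}\omega\le\pi/2$, including its two ends. Differentiation gives
$$P_\lambda'=(\cos\omega-\cos\phi)F,\qquad Q_\lambda'=(\sin\omega-\sin\phi)F .$$

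The function $p_\lambda=\operatorname{Im}P_\lambda$ vanishes on gaps. Along a band its derivative is $F\sinh\rho$, which is first nonnegative and then nonpositive. So $p_\lambda\ge0$ on $\mathbb R$. Being bounded below, it is nonnegative in $\mathbb H$. Likewise $r_\lambda=\operatorname{Im}Q_\lambda$ is nonnegative and vanishes on bands.

Put $N_\lambda=p_\lambda\cos\phi+r_\lambda\sin\phi$. A nonnegative harmonic function $v$ in $\mathbb H$ satisfies $|\nabla v|\le v/y$. Therefore
$$|F\sin(\omega-\phi)|=|Q_\lambda'\cos\phi-P_\lambda'\sin\phi|\le CN_\lambda/y .\tag{9.1}$$
Also $|\nabla N_\lambda|=|F|\,|1-\cos(\omega-\phi)|\le|F|\,|\sin(\omega-\phi)|^2$. Using (9.1) for both $\lambda$ and $0$, we obtain
$$|\nabla N_\lambda|\le CN_0N_\lambda/y^2 .\tag{9.2}$$

For $\lambda=0$ this says $|\nabla(1/N_0)|\le Cy^{-2}$. So $1/N_0$ equals a constant plus $O(1/y)$, uniformly in $t$. The constant is positive, because $N_0(iy)=o(y)$. Together with (9.1), this gives $y_1$ such that
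$$0<c\le N_0\le C\quad\text{and}\quad|B|\le\tfrac12\qquad\text{for }y\ge y_1 .\tag{9.3}$$

**Step 2: $\beta$ is bounded near $\mathbb R$.** Suppose $|B(w_0)|\le\frac12$ at $w_0=t_0+iy_0$. Then $\omega(w_0)$ lies in a fixed compact subset of the open strip. The Poisson formula for $\theta$ shows that an interval $|t-t_0|\le C_0y_0$ meets both a band and a gap. The Schwarz–Pick lemma for $q^2$ gives
$$|\cos\omega|+|\sin\omega|\le C(y_0/y)^{1/2}\qquad(|t-t_0|\le C_0y_0,\ 0<y\le y_0).\tag{9.4}$$
Integrating from zeros of $p$ and $r$ in this interval shows that $\Theta=(p^2+r^2)/y^2$ satisfies $\Theta(w_0)\le C$.

On the other hand, put $a=p/y$. Then $|P'|\le a$ and $\operatorname{Re}P'=a+ya_y$, so
$$\operatorname{Re}(P'^2)\ge2(a+ya_y)^2-a^2\ge a^2+2y(a^2)_y .$$
Add the same inequality for $Q$. Since $P'^2+Q'^2=1$, we get $1\ge\Theta+2y\Theta_y$. Thus $\sqrt y\,(\Theta-1)$ is nonincreasing in $y$.

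By Cauchy–Schwarz, $\Theta\ge(1+N_0/y)^2$. So (9.3) gives $\Theta-1\ge cy^{-1/2}$ for $y\le y_1$. Consequently $|B|>\frac12$ in some strip $0<y<2y_2$, with $y_2\le y_1$. By reflection, $\beta$ and $\beta'$ are bounded for $|y|\le y_2$.

**Step 3: the extremal $\lambda$.** Take $\lambda=1/\sup_{\mathbb R}\beta>0$, and choose real $t_j$ with $F(t_j)\to0$. Along a subsequence, either $p_\lambda(t_j)=0$ for all $j$ or $r_\lambda(t_j)=0$ for all $j$. The two cases are symmetric, so assume the first.

By (9.3) and (9.4), $|P_\lambda'|+|Q_\lambda'|\le Cy^{-1/2}|F|$ for $y\le y_2$. Hence
$$p_\lambda(t_j+iy)\le C\big(F(t_j)y^{1/2}+y^{3/2}\big)\qquad(y\le y_2).$$
Since $p_\lambda/y$ is nonincreasing in $y$, letting $j\to\infty$ and then $y\to0$ gives $p_\lambda(t_j+iy_1)\to0$.

By Harnack's inequality, $P_\lambda'(t_j+\cdot)\to0$ locally uniformly in $\mathbb H$. The same holds for $Q_\lambda'=-\cot(\frac{\omega+\phi}2)P_\lambda'$, because the modulus of this cotangent is bounded above and below. Integrate $Q_\lambda'$ from a point of $E$ within distance $C_0y_1$ of $t_j$, using the bound $Cy^{-1/2}$ near the axis. This gives $r_\lambda(t_j+iy_1)\to0$. So $N_\lambda(t_j+iy_1)\to0$.

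If $N_\lambda$ were positive, (9.2) and (9.3) would give $|\nabla\log N_\lambda|\le Cy^{-2}$ for $y\ge y_1$. Then $N_\lambda$ would be bounded away from zero there, which it is not. Hence $N_\lambda\equiv0$, and $F\equiv0$ by (9.1).

Thus $B=e^{i(w/\lambda+c)}$, and $E$ is periodic with one band per period. Conversely, for such a set $r$ is periodic by Section 8. It therefore takes the same value on all bands, and $\Omega_E$ is exceptional. By [T1], these are the domains of [BSS]. ∎

## References

- [BSS] G. R. Baker, P. G. Saffman, J. S. Sheffield, *Structure of a linear array of hollow vortices of finite cross-section*, J. Fluid Mech. 74 (1976).
- [BK] J. Basulto, N. Kamburov, *Nontrivial periodic solutions to the one-phase free boundary problem*, arXiv:2610.05257.
- [Bi] Y. Bi, *Minimal surfaces with density two at infinity*, arXiv:2611.08212.
- [CMPT] V. Chousionis, J. Mateu, L. Prat, X. Tolsa, *Calderón–Zygmund kernels and rectifiability in the plane*, Adv. Math. 231 (2012).
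- [EL] A. Eremenko, E. Lundberg, *Quasi-exceptional domains*, Pacific J. Math. 276 (2015); arXiv:1405.7754.
- [HHP] L. Hauswirth, F. Hélein, F. Pacard, *On an overdetermined elliptic problem*, Pacific J. Math. 250 (2011).
- [KL] D. Khavinson, E. Lundberg, *A note on arclength null quadrature domains*, arXiv:2005.09822.
- [KLT] D. Khavinson, E. Lundberg, R. Teodorescu, *An overdetermined problem in potential theory*, Pacific J. Math. 265 (2013); arXiv:1205.5165.
- [M] M. S. Melnikov, *Analytic capacity: discrete approach and curvature of measure*, Sb. Math. 186 (1995).
- [S] M. Sakai, *Null quadrature domains*, J. Analyse Math. 40 (1981).
- [TV] X. Tolsa, J. Verdera, *May the Cauchy transform of a non-trivial finite measure vanish on the support of the measure?*, Ann. Acad. Sci. Fenn. Math. 31 (2006).
- [T1] M. Traizet, *Classification of the solutions to an overdetermined elliptic problem in the plane*, Geom. Funct. Anal. 24 (2014); arXiv:1301.6927.
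- [T2] M. Traizet, *Hollow vortices and minimal surfaces*, arXiv:1407.5308.
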